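\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,enumerate,colonequals}
\usepackage{hyperref}

\newcommand{\defi}[1]{\textsf{#1}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qbar}{{\overline{\Q}}}
\newcommand{\kbar}{{\overline{k}}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\mm}{\mathsf{m}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Rational points on dynatomic curves]{Rational points on dynatomic curves and \\ subpolynomial bounds for preperiodic points}
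\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $g \in \Q[z]$ have degree at least $3$, and let $K$ be a number field.
If $c \in K$ is nonintegral at $s$ primes, then every $K$-rational preperiodic point of $g(z)+c$ lies on a dynatomic curve of degree at most $\exp(C\sqrt{\log(s+2)})$.
It follows that the number of these points obeys a bound of the same shape; the previous bound for general $g$ had order $s \log s$.
For $z^3+c$, where uniform boundedness is open when $\sqrt{-3} \in K$, every finite orbit in $K$ has $O(\sqrt{\log(s+2)})$ elements.
The results are unconditional and effective.
\end{abstract}

\maketitle

\section{Introduction}\label{S:introduction}

\subsection{Dynatomic curves}

Let $g \in \Q[z]$ be a polynomial of degree $d \ge 3$, and let $K$ be a number field.
Both are fixed throughout.
Put $f = f_c \colonequals g(z)+c$, and write $f^i$ for its $i$th iterate.
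A point is \defi{preperiodic} if its forward orbit is finite.
A \defi{dynatomic curve} is an irreducible component of one of the curves $f^j(z)=f^i(z)$ in $\Aff^2_{\Qbar}$, where $j>i \ge 0$.
Its \defi{degree} is the degree of its projection to the $c$-line.
Thus $x$ is preperiodic for $f_c$ exactly when $(x,c)$ lies on a dynatomic curve.

\subsection{Points with few bad primes}

The Morton--Silverman conjecture \cite{MS94} predicts that finitely many dynatomic curves account for all such pairs $(x,c) \in K^2$.
For $c \in K$, let $s(c)$ be the number of primes of $K$ at which $c$ is not integral.
Our main result says that a pair lying only on curves of large degree must have an enormous number of these primes.

\begin{theorem}\label{T:degree}
There is an effectively computable $C=C(g,K)$ such that if $c \in K$ and $x \in K$ is preperiodic for $f_c$, then $(x,c)$ lies on a dynatomic curve of degree at most
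\[
	\exp\left(C \sqrt{\log(s(c)+2)}\right).
\]
\end{theorem}

The proof starts from Runge's method, in the form given by Bombieri \cite{Bom83}: a function that is small at the relevant cusps must vanish at the given point.
For one curve this bounds the height of the point.
It does not exclude the point, and we have infinitely many curves to consider.
We therefore work on surfaces.

Let $x_0,x_1,\ldots$ be the orbit, and write $s=s(c)$.
With minor exceptions, the divided differences $(x_{i+1}-x_{j+1})/(x_i-x_j)$ become $\ell$th powers in a fixed number field, where $\ell$ is a prime dividing $d-1$.
A window of $w$ consecutive points of the orbit supplies about $w^2$ of them.
So our point lifts to a Kummer cover of the plane whose degree is about $s$ already for $w \approx \sqrt{\log s}$.
The key fact is that differentiating a function on this cover raises its degree and height by only $O(w)$.
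An auxiliary polynomial then produces a curve through the point whose degree and height are $O(s)$.
Since the height of $c$ is at least of order $s \log s$, there is room to prove a gap principle for such curves.
The gap principle lets us slide the window along the entire orbit, and this forces the curve to be dynatomic.
See Section~\ref{S:proof}.

\begin{remark}
For periodic points of $z^d+c$, the statement about $\ell$th powers is due to Zhang \cite[\S2]{Zha26}, who builds on Benedetto's product identity \cite{Ben01}; see also the dynamical units of \cite{MS95}.
Lemma~\ref{L:descent} adapts Zhang's observation to our setting.
The idea of strengthening Runge's method by an unramified cover appears, for a fixed curve, in Levin's work \cite[\S3]{Lev08}.
The sliding argument is in the spirit of Gelfond's transcendence criterion.
\end{remark}

\subsection{Counting preperiodic points}

Benedetto \cite{Ben07} proved that a polynomial of given degree over $K$ with $s$ bad places has $O(s \log s)$ preperiodic points in $K$.
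For the families $g(z)+c$, we obtain a bound smaller than every positive power of $s$.

\begin{theorem}\label{T:count}
There is an effectively computable $C=C(g,K)$ such that for every $c \in K$, the number of preperiodic points of $g(z)+c$ in $K$ is at most
\[
	\exp\left(C \sqrt{\log(s(c)+2)}\right).
\]
\end{theorem}

When $g=z^d$, the degrees of the dynatomic curves are known, and the bound on individual orbits becomes much smaller.

\begin{theorem}\label{T:unicritical}
Let $d \ge 3$.
There is an effectively computable $C=C(d,K)$ such that for every $c \in K$, every finite orbit of $z^d+c$ in $K$ has at most $C\sqrt{\log(s(c)+2)}$ elements.
\end{theorem}

In other words, if $n$ is large and $z^3+c$ has a $K$-rational point of period $n$, then $c$ has at least $\exp(\delta n^2)$ bad primes, where $\delta=\delta(K)>0$.
In terms of the multiplicative height $H(c)$, the period is $O(\sqrt{\log\log H(c)})$ as $H(c) \to \infty$; Benedetto's theorem gives $O(\log H(c))$.
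Section~\ref{S:counting} deduces Theorems~\ref{T:count} and~\ref{T:unicritical} from Theorem~\ref{T:degree}.

\begin{remark}
Doyle and Poonen \cite{DP20} proved uniform boundedness for $z^d+c$ over function fields, and reduced the number field case to bounding periods.
Ji and Xie \cite{JX26} treat all one-parameter families over complex function fields.
Over number fields, Looper \cite{Loo21a,Loo21b} obtains uniform bounds from $abc$-type conjectures.
Zhang \cite{Zha26} proves uniform boundedness over $K$ for $z^d+c$ when $d \ge 4$, when $d=3$ and $\sqrt{-3} \notin K$, and for some related families.
In those cases his bounds do not grow with $s(c)$, so they are stronger than ours.
For $z^3+c$ with $\sqrt{-3} \in K$, and for general $g$ of any degree, we know of no published improvement on the order of Benedetto's bound.
\end{remark}

\begin{remark}
We do not prove uniform boundedness, since our bounds still grow with $s(c)$.
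The method also says nothing about $d=2$, because no prime divides $d-1$.
Our constants depend on the class group of $K$, and not just on $[K:\Q]$.
\end{remark}

\subsection{Notation}

Implied constants are effective and depend only on $g$ and $K$.
An \defi{adelic constant} is a family $(C_v)$ of real numbers $\ge 1$, indexed by the places of $\Q$ and depending only on $g$ and $K$, with $C_v=1$ for almost all $v$.
Its value may change from line to line.
For a place $v$ of a number field, $|\cdot|_v$ extends the usual absolute value on $\Q$, the number $C_v$ is the one for the place below, and $n_v$ is the local degree divided by the global degree.
Let $h$ be the absolute logarithmic Weil height.
For a polynomial $G$, let $\|G\|_v$ be the sum of the absolute values of the coefficients if $v$ is archimedean, and their maximum otherwise.

Let $g_d$ be the leading coefficient of $g$.
Substitute $c=-g_d u^d$, and put
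\[
	F(z) \colonequals g(z)-g_d u^d, \qquad t \colonequals 1/u, \qquad k \colonequals \Qbar(u), \qquad N \colonequals d-1.
\]
Let $q(z,z')$ be the polynomial $(g(z)-g(z'))/(z-z')$.
Fix a prime $\ell \mid N$, taking $\ell=2$ if $d$ is odd.

\section{Expansions at infinity}\label{S:expansions}

Let $\Sigma$ be the set of sequences $\sigma=(\sigma_0,\sigma_1,\ldots)$ of $d$th roots of unity.
Write $\sigma^{(i)}=(\sigma_i,\sigma_{i+1},\ldots)$.
For $\sigma \ne \tau$, let $L(\sigma,\tau)$ be the first index at which they differ.
The coding below is standard; compare \cite[Lemma~1]{Mor96} and \cite[\S4]{DP20}.
We need estimates that are uniform in $\sigma$.

\begin{lemma}\label{L:coding}
There exist a number field $K_0 \supseteq \Q(\mu_d,\mu_\ell)$, an adelic constant $(\rho_v)$, and series $z_\sigma \in \Q(\mu_d)((t))$ for $\sigma \in \Sigma$, with the following properties for every place $v$ of $K_0$.
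Put $\DD_v = \{t \in \C_v : |t|_v<1/\rho_v\}$.
\begin{enumerate}[\upshape (a)]
\item We have $F(z_\sigma)=z_{\sigma^{(1)}}$.
The series $tz_\sigma$ is a power series with constant term $\sigma_0$.
It converges on $\DD_v$, and $|tz_\sigma-\sigma_0|_v<1$ there.
\item If $\sigma \ne \tau$ and $L=L(\sigma,\tau)$, then $z_\sigma-z_\tau$ has leading term
\[
	(\sigma_L-\tau_L) \prod_{i<L} (d g_d \sigma_i^N)^{-1} \cdot t^{NL-1}.
\]
\item In (b), $t^{1-NL}(z_\sigma-z_\tau)$ is the $\ell$th power of a series in $K_0[[t]]$ that converges and has no zeros on $\DD_v$.
\item For $j>i$, the roots of $F^j(z)-F^i(z)$ are simple, and they are the $z_\sigma$ with $\sigma^{(j)}=\sigma^{(i)}$.
The same holds after specializing $t$ to a nonzero point of $\DD_v$.
\end{enumerate}
\end{lemma}

\begin{proof}
With $y=tz$ and $y'=tz'$, the equation $F(z)=z'$ reads $G(y,t)=t^N y'$, where $G(y,t)=t^d g(y/t)-g_d \in \Q[y,t]$.
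Since $G(y,0)=g_d(y^d-1)$ has simple roots, for each $\alpha \in \mu_d$ there is a power series $\phi_\alpha(t,y')$ over $\Q(\mu_d)$ solving this equation, with $\phi_\alpha(0,y')=\alpha$.
Consider the disk $|y'|_v \le 2$ if $v$ is archimedean, and $|y'|_v \le 1$ otherwise.
If $\rho_v$ is large, then for $t \in \DD_v$ the map $\phi_\alpha(t,\cdot)$ contracts this disk into any prescribed neighborhood of $\alpha$.
For almost all $v$ the coefficients are integral, and we take $\rho_v=1$.
Define $tz_\sigma$ as the limit of $\phi_{\sigma_0} \circ \cdots \circ \phi_{\sigma_i}(0)$.
The limit exists both $t$-adically and uniformly on smaller disks in $\DD_v$.
This proves~(a).

For (b) and (c), write
\[
	z_\sigma-z_\tau = (z_{\sigma^{(L)}}-z_{\tau^{(L)}}) \prod_{i<L} q(z_{\sigma^{(i)}},z_{\tau^{(i)}})^{-1}.
\]
The first factor has leading term $(\sigma_L-\tau_L)t^{-1}$, and $q(z_{\sigma^{(i)}},z_{\tau^{(i)}})$ has leading term $dg_d\sigma_i^N t^{-N}$.
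Divide each by its leading term.
After increasing finitely many $\rho_v$, independently of $\sigma$ and $\tau$, the quotients are so close to $1$ on $\DD_v$ that the binomial series gives their $\ell$th roots.
Choose $K_0$ to contain $\ell$th roots of the finitely many leading coefficients of these factors.

Finally, there are $d^j$ sequences with $\sigma^{(j)}=\sigma^{(i)}$.
By (a) and (c) they give $d^j$ distinct roots, which proves~(d).
\end{proof}

Let $\xi \in \kbar$ be preperiodic for $F$.
Then $\xi$ is integral over $\Qbar[u]$.
By Lemma~\ref{L:coding}(d), its minimal polynomial over $k$ is $\prod_{\sigma \in \calA(\xi)}(z-z_\sigma)$ for a finite set $\calA(\xi) \subset \Sigma$.
The next lemma is a discriminant estimate of the kind used in \cite{Ben07}.

\begin{lemma}\label{L:words}
Let $\xi \in \kbar$ be preperiodic of degree $D$ over $k$.
\begin{enumerate}[\upshape (a)]
\item The discriminant of its minimal polynomial has degree $O(D \log 2D)$ in $u$.
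\item If some word of length $\lambda \ge 1$ begins no element of $\calA(\xi)$, then $\log D=O(\lambda)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{L:coding}(b), the discriminant has degree $D(D-1)-N\sum_{\sigma \ne \tau}L(\sigma,\tau)$.
Let $D_\omega$ be the number of elements of $\calA(\xi)$ beginning with the word $\omega$.
Then
\[
	\sum_{\sigma \ne \tau} L(\sigma,\tau) = \sum_{l \ge 1} \Bigl( \sum_{|\omega|=l} D_\omega^2 - D \Bigr).
\]
The $l$th term is nonnegative, and at least $D^2d^{-l}-D$ by Cauchy--Schwarz.
Keeping the terms with $l \le \lceil \log_d D \rceil$ gives~(a).
In (b) we may assume $\lambda \le \log_d D$.
The missing word improves the bound for the $\lambda$th term by at least $D^2d^{-2\lambda}$.
The discriminant has nonnegative degree, so $D^2d^{-2\lambda}=O(D\log 2D)$.
\end{proof}

\section{Kummer theory}\label{S:Kummer}

For $0 \le i<j$, put $q_{ij} \colonequals q(F^i(z),F^j(z)) \in \Q[u,z]$.

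\subsection{Rational points}\label{S:descent}

Let $c \in K$, and choose $u_0 \in \Qbar$ with $c=-g_du_0^d$.
Let $x \in K$ be a point that enters an $n$-cycle of $f_c$ after exactly $m$ steps.
Write $x_i=f_c^i(x)$, so that $q_{ij}(x)=q(x_i,x_j)$.
Call a pair $(i,j)$ \defi{admissible} if $j-i \ge 2$, $i \ne m-1$, and either $n \nmid j-i$ or $n=1$.
For such a pair, put
\[
	p_{ij} \colonequals
	\begin{cases} q_{ij} & \text{if $n>1$,} \\ q_{ij}\, q_{i,i+1}^{\ell-1} & \text{if $n=1$.} \end{cases}
\]

\begin{lemma}\label{L:descent}
There is a number field $K_1 \supseteq K$, depending only on $g$ and $K$, such that $p_{ij}(x)$ is a nonzero $\ell$th power in $K_1$ whenever $(i,j)$ is admissible and $x_{i+1} \ne x_{j+1}$.
\end{lemma}

\begin{proof}
If $n=1$, the hypothesis means that $i+1<m$.
So $p_{ij}(x) \ne 0$ in all cases.
Let $v \nmid d$ be a finite place of $K$ with $\rho_v=1$, at which $g$ is integral and $g_d$ is a unit.
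We show that $\ell \mid v(p_{ij}(x))$.
This suffices, since the classes in $K^\times/K^{\times\ell}$ satisfying all these conditions form a finite group.

\emph{Case I: $v(c)<0$.}
By Lemma~\ref{L:coding}, $|x|_v=|u_0|_v$, so this number lies in $|K^\times|_v$.
A series without zeros on $\DD_v$ has constant absolute value there.
So by the same lemma, each nonzero difference of points of the orbit has absolute value in $|u_0|_v^{1+N\Z}$.
Each factor of $p_{ij}(x)$ is a ratio of two such differences, so its valuation is divisible by $N$.

\emph{Case II: $v(c) \ge 0$.}
The orbit is integral; let a bar denote reduction.
There is nothing to prove unless $v(q_{ij'}(x))>0$ for a factor $q_{ij'}$ of $p_{ij}$.
Then $\bar x_{i+1}=\bar x_{j'+1}$, so $\bar x_{i+1}$ lies on a cycle of $\bar f$ whose length $n'$ divides $j'-i$.

Suppose that this cycle contains no zero of $\bar f'$.
Then $\bar x_i$ is not on the cycle, since otherwise $\bar x_i=\bar x_{j'}$ and $q(\bar x_i,\bar x_{j'})=\bar f'(\bar x_i) \ne 0$.
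On the other hand, $f$ is injective on the union of the residue disks of the cycle, so the preperiodic point $x_{i+1}$ is periodic.
Hence $i=m-1$, which is excluded.

Therefore $f^{n'}$ strictly decreases distances on each of these disks, and $n=n'$.
If $n>1$, this contradicts admissibility.
If $n=1$, then $v(x_l-x_m)$ is strictly increasing for $i \le l \le m$.
It follows that $q_{ij}(x)$ and $q_{i,i+1}(x)$ both have valuation $v(x_{i+1}-x_m)-v(x_i-x_m)$, so $\ell \mid v(p_{ij}(x))$.
\end{proof}

\subsection{Generic points}

At generic points the $q_{ij}$ behave in the opposite way.

\begin{lemma}\label{L:independence}
There is a constant $C_0$ such that the following hold for all $w \ge 2$.
\begin{enumerate}[\upshape (a)]
\item The $q_{ij}$ with $0 \le i<j<w$ are independent modulo $\ell$th powers in $k(z)$.
\item If $\xi \in \kbar$ is preperiodic and $\log [k(\xi):k] \ge C_0w$, then the $q_{ij}(\xi)$ with $0 \le i<j<w$ are nonzero and independent modulo $\ell$th powers in $k(\xi)$.
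\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Pi=\prod q_{ij}^{e_{ij}}$, with $0 \le e_{ij}<\ell$ not all zero.
Among the pairs that occur, fix $(i,j)$ with $r \colonequals j-i$ maximal.
Choose $\sigma$ such that $\sigma^{(i+1)}$ has exact period $r$ and $\sigma_i \ne \sigma_j$.
Then $q_{ij}(z_\sigma)=0$.

Let $(i',j')$ be another pair that occurs, and put $r'=j'-i'$.
We claim that $q_{i'j'}(z_\tau)$ is nonzero, with leading term independent of $\tau$, for all $\tau$ that agree with $\sigma$ at the indices less than $3w$.
This is clear if $\sigma_{i'}=\sigma_{j'}$.
Otherwise, by Lemma~\ref{L:coding}(b), it suffices to find $l$ with $i'<l<2w$ and $\sigma_l \ne \sigma_{l+r'}$.
If $r'<r$, one of the $r$ integers following $\max(i,i')$ works.
If $r'=r$, then $i'<i$, and $l=i$ works.

(a) By the claim, $z_\sigma$ is a zero of no factor of $\Pi$ other than $q_{ij}$.
It is a simple zero of $q_{ij}$, because $q_{ij}$ divides $F^{j+1}(z)-F^{i+1}(z)$.
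So $\Pi$ is not an $\ell$th power.

(b) If $C_0$ is large, Lemma~\ref{L:words}(b) provides, for each $\zeta \in \mu_d-\{1\}$, some $\tau \in \calA(\xi)$ that agrees with $\sigma$ below index $3w$ and has $\tau_{3w}=\zeta\sigma_{3w}$.
By the claim and Lemma~\ref{L:coding}(b), $\Pi(z_\tau)$ has leading coefficient $\beta(1-\zeta)^{e_{ij}}$, with $\beta \ne 0$ independent of $\zeta$.
In particular, $\Pi(\xi) \ne 0$.

Suppose that $\Pi(\xi)$ has an $\ell$th root in $k(\xi)$.
Let $\eta$ be the constant multiple of this root whose leading coefficient at one chosen $\tau$ is $1$.
The minimal polynomial of $\xi$ and all the $z_\tau$ are defined over $\Q(\mu_d)$.
So $\Gal(\Qbar/\Q(\mu_d))$ acts on $k(\xi)$, fixing $\eta^\ell$ and the chosen leading coefficient.
It therefore fixes $\eta$, and all expansions of $\eta$ have coefficients in $\Q(\mu_d)$.
Hence $(1-\zeta)/(1-\zeta')$ is an $\ell$th power in $\Q(\mu_d)$ for all $\zeta,\zeta' \in \mu_d-\{1\}$.

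This is false.
If $d$ is odd, then $\ell=2$, and $(1-\zeta)/(1-\zeta^{-1})=-\zeta$ is not a square in $\Q(\mu_d)$.
If $d$ is even, then $\ell$ is odd; take $\zeta=-1$, and take $\zeta'$ of order $4$ or of odd prime order.
Then the valuation of $2/(1-\zeta')$ at a prime above $2$ is a power of $2$, so it is not divisible by $\ell$.
\end{proof}

\section{Heights of algebraic functions}\label{S:heights}

For a nonzero polynomial $\Psi$ over a number field, let $\mm(\Psi)=\sum_v n_v \log M_v(\Psi)$, where $M_v$ is the Mahler measure if $v$ is archimedean and the Gauss norm otherwise.
Then $\mm$ is nonnegative and additive on products, and $\mm(u-\alpha)=h(\alpha)$; see \cite[\S1.6]{BG06}.

For a number field $E$, equip $E(u)$ with the following measured family of absolute values:
\begin{itemize}
\item for each finite $v$, the Gauss norm, with mass $n_v$;
\item for each archimedean $v$, evaluation at the transcendental points of the circle $|u|_v=1$, with uniform measure of total mass $n_v$;
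\item for each monic irreducible $\pi \in E[u]$, the absolute value $\exp(-\ord_\pi)$, with mass $\mm(\pi)$.
\end{itemize}
They satisfy the product formula, by additivity of $\mm$.
For a tuple $\eta=(\eta_1,\ldots,\eta_r)$ in $\kbar$, define $\hh(\eta)$ by averaging $\log\max(1,|\eta_1|,\ldots,|\eta_r|)$ over the conjugates of $\eta$ and integrating over this family.
The result is independent of $E$.
It is one of Moriwaki's heights \cite{Mor00}.

\begin{lemma}\label{L:heights}
\hfill
\begin{enumerate}[\upshape (a)]
\item For a polynomial $G$ over $\Q$, we have $\hh(G(\eta)) \le (\deg G)\hh(\eta)+\sum_v \log^+\|G\|_v$.
\item If $\Psi \in \Qbar[u,Y]$ is nonzero, the sum of $\hh$ over its roots in $\kbar$, counted with multiplicity, is at most $\mm(\Psi)$.
Equality holds if $\Psi$ is primitive over $\Qbar[u]$.
\item Let $\varphi$ be a nonzero element of a degree $D$ extension of $k$, and let $u_0 \in \Qbar$.
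If $\varphi$ has at least $\nu$ zeros above $u=u_0$, counted with multiplicity, then $\nu\, h(u_0) \le D\,\hh(\varphi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is the triangle inequality.
For (b), let $a(u)$ be the leading coefficient of $\Psi$ in $Y$.
By Jensen's formula and Gauss's lemma, the first two kinds of absolute values contribute $\mm(\Psi)-\mm(a)$.
The third kind contributes $\mm(a)-\mm(\gamma)$, where $\gamma \in \Qbar[u]$ is the content of $\Psi$.
For (c), let $\Psi$ be the characteristic polynomial of $\varphi$, scaled to be primitive.
Then $(u-u_0)^\nu$ divides $\Psi(u,0)$, so $\nu h(u_0) \le \mm(\Psi(u,0)) \le \mm(\Psi)=D\hh(\varphi)$.
\end{proof}

\section{Rational points on dynatomic curves}\label{S:proof}

We now prove Theorem~\ref{T:degree}.
Keep the notation $x,c,u_0,m,n$ of Section~\ref{S:descent}.

\subsection{Choice of parameters}\label{S:parameters}

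The field $K' \colonequals K_0K_1(u_0)$ has degree $O(1)$.
Let $T$ be the set of its places $v$ with $|u_0|_v>\rho_v$.
Then $\#T=O(s(c)+1)$, and
\begin{equation}\label{E:mass}
	\sum_{v \in T} n_v \log(|u_0|_v/\rho_v) \ge h(u_0)-O(1).
\end{equation}
Put $S=\max(\#T,S_0)$ and $w=\lceil 3\sqrt{\log S}\,\rceil$.
Here $S_0$ is a large constant to be chosen last; until the final step, implied constants do not depend on it.

A place in $T$ above a prime $p$ contributes at least $(\log p)/[K':\Q]$ to $h(u_0)$, and at most $[K':\Q]$ places lie above $p$.
So there is a constant $\epsilon>0$ such that
\begin{equation}\label{E:large}
	h(u_0) \ge \epsilon w^2 S
\end{equation}
whenever $\#T \ge S_0$.
If \eqref{E:large} fails, then $S=S_0$ and $h(c)$ is bounded.
By Northcott's theorem, this leaves an effectively computable finite set of pairs $(x,c)$, which we may ignore.
Thus we assume~\eqref{E:large}.

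If $m+n \le w$, then $(x,c)$ lies on a dynatomic curve of degree at most $d^w$, as required.
So we also assume that $m+n>w$.

Let $R$ be the least nonnegative integer such that
\[
	\Delta \colonequals d^w \ell^R \ge C_1 S/w,
\]
where the constant $C_1 \ge 1$ is specified in the proof of Proposition~\ref{P:auxiliary}.
We have $d^w=S^{o(1)}$ and $2^{w^2/5} \ge S^{6/5}$.
So for large $S_0$,
\begin{equation}\label{E:Delta}
	R \le w^2/5 \qquad\text{and}\qquad \Delta \le \ell C_1 S/w.
\end{equation}

\subsection{Windows}

A \defi{window} is a pair $(a,E)$ such that, with $b \colonequals a+w$,
\begin{itemize}
\item $a \ge 0$ and the points $x_a,\ldots,x_b$ are distinct; and
\item $E$ is a set of $R$ admissible pairs $(i,j)$ with $a \le i<j<b$.
\end{itemize}
The first condition holds for all $a \ge 0$ if $n>w$, and holds when $b<m+n$ if $n \le w$.
At least $w^2/4-O(w)$ pairs with $a<i<j<b$ are admissible.
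So by \eqref{E:Delta}, each such $a$ has a window in which $E$ does not involve the index $a$.

Fix a window.
Let $X_a$ be a variable, put $X_i=F^{i-a}(X_a)$ for $a \le i \le b$, and view $q_{ij}=q(X_i,X_j)$ and $p_{ij}$ as polynomials in $u$ and $X_a$.
Define the surface
\[
	V \colonequals \Spec \Qbar[u,X_a][\,r_{ij} : (i,j) \in E\,]/(r_{ij}^\ell-p_{ij}).
\]
It is integral, by Lemma~\ref{L:independence}(a).
We call $u$, the $X_i$, and the $r_{ij}$ its \defi{coordinates}.
Its coordinate ring is free of rank $\Delta$ over $\Qbar[u,X_b]$, with basis
\begin{equation}\label{E:basis}
	\prod_{a \le i<b} X_i^{\alpha_i} \prod_{(i,j) \in E} r_{ij}^{\beta_{ij}}, \qquad 0 \le \alpha_i<d, \quad 0 \le \beta_{ij}<\ell.
\end{equation}

Using Lemma~\ref{L:descent}, choose $\ell$th roots $y_{ij} \in K'$ of the numbers $p_{ij}(x)$, once for all windows, with equal numbers receiving equal roots.
Let $P \in V(K')$ be the point $u=u_0$, $X_i=x_i$, $r_{ij}=y_{ij}$.

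Let $v \in T$.
By Lemma~\ref{L:coding}(d), there is $\sigma \in \Sigma$ with $x_i=z_{\sigma^{(i)}}(1/u_0)$ in $\C_v$ for all $i$.
By Lemma~\ref{L:coding}(c) and $\ell \mid N$, the series $p_{ij}(z_\sigma)$ has an $\ell$th root in $K_0((t))$, which we normalize to take the value $y_{ij}$ at $t=1/u_0$.
These series define a point $\gamma_v$ of $V$ over $K_0((t))$ that specializes $v$-adically to $P$.
For each coordinate $Y$ and \emph{every} place $v'$ of $K_0$,
\begin{equation}\label{E:arc}
	t^N Y(\gamma_v) \text{ is a power series that converges and is bounded by $C_{v'}$ on $\DD_{v'}$.}
\end{equation}
For $Y=r_{ij}$, the bound holds because $t^{N\ell}p_{ij}$ is a fixed polynomial in $t$ and at most three of the $tX_l$.

We also need a bound at the other end of the $u$-line.
If $|u|_v \le 1$ and $|z|_v>C_v$, then $|F(z)|_v \ge |z|_v$.
Hence at any point of $V$ with $|u|_v \le 1$, we have $|X_i|_v \le \max(C_v,|X_b|_v)$, and every coordinate $Y$ satisfies
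\begin{equation}\label{E:escape}
	|Y|_v \le C_v \max(1,|X_b|_v)^N.
\end{equation}
This applies to all the absolute values of Section~\ref{S:heights}, with constant $1$ for those of the third kind.

\subsection{The auxiliary polynomial}

Say that a function on $V$ has \defi{size} $O(\lambda)$ if it is given by a polynomial $G$ over $\Q$ in the coordinates, with $\deg G=O(\lambda)$ and $\|G\|_v \le C_v^\lambda$ for all $v$.
Put
\[
	B \colonequals \prod_{a \le i<b}(X_i-X_b), \qquad \theta_1 \colonequals B\frac{\partial}{\partial u}, \qquad \theta_2 \colonequals B\frac{\partial}{\partial X_a}.
\]
Although $V$ is defined by about $w^2$ radicals, the $w$ factors of $B$ clear all the denominators.

\begin{lemma}\label{L:derivations}
The derivations $\theta_1$ and $\theta_2$ map each coordinate to a function of size $O(w)$.
Where $B \ne 0$, and in particular at $P$, the surface $V$ is \'etale over the $(u,X_a)$-plane.
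\end{lemma}

\begin{proof}
By the chain rule, the partial derivatives of the $X_i$ have size $O(w)$.
For $a \le i<j \le b$,
\[
	(X_i-X_j) \prod_{0 \le l<b-j} q_{i+l,j+l} = X_{i+b-j}-X_b.
\]
So $B/(X_i-X_j)$ has size $O(w)$, and $q_{ij}$ divides $B$ when $j<b$.
The latter gives the second assertion.
Since $q_{ij}=(X_{i+1}-X_{j+1})/(X_i-X_j)$, the former shows that $\theta_\alpha(q_{ij})/q_{ij}$ has size $O(w)$.
Finally, $\theta_\alpha(r_{ij})=r_{ij}\,\theta_\alpha(p_{ij})/(\ell p_{ij})$.
\end{proof}

Consequently, a word of length $j \le 2w$ in $\theta_1,\theta_2$ raises degrees by $O(jw)$, and it maps functions of size $O(w^2)$ to functions of size $O(w^2)$.

\begin{proposition}\label{P:auxiliary}
There is a nonzero function $Q$ on $V$, of size $O(w^2)$, whose multiplicity at $P$ is greater than $2w$.
\end{proposition}

\begin{proof}
Let $M=2C_2w^2+1$, where $C_2$ is a positive integer that is large compared with the constants in Lemma~\ref{L:derivations}.
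Multiply the elements \eqref{E:basis} by $u^\alpha X_b^\beta$ for $0 \le \alpha,\beta<w^2$.
This gives $\Delta w^4 \ge C_1Sw^3$ linearly independent monomials of degree $O(w^2)$.
We seek a nonzero $\Z$-linear combination $Q$ of them such that
\begin{equation}\label{E:conditions}
	\ord_t\, (\theta_2^j Q)(\gamma_v) \ge M \qquad\text{for all $v \in T$ and $0 \le j \le 2w$.}
\end{equation}
By \eqref{E:arc} and Cauchy's estimates, this is a system of $O(Sw^3)$ linear equations over $K_0$ whose coefficients are bounded by $C_{v'}^{w^2}$ at each place $v'$.
It is therefore equivalent to $O(Sw^3)$ equations with integer coefficients of absolute value $\exp(O(w^2))$.
These constants do not depend on $C_1$.
Choose $C_1$ so that there are at least twice as many unknowns as equations.
Siegel's lemma \cite[\S2.9]{BG06} then gives a nonzero solution bounded by the number of unknowns times the largest coefficient.
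Since $\log S=O(w^2)$, the resulting $Q$ has size $O(w^2)$.

We claim that for every word $\theta$ of length $j \le 2w$ in $\theta_1,\theta_2$, and every $v \in T$,
\begin{equation}\label{E:all words}
	\ord_t\,(\theta Q)(\gamma_v) \ge M-C_2wj.
\end{equation}
Use induction on $j$, and then on the number of occurrences of $\theta_1$.
If there are none, apply \eqref{E:conditions}.
Next, we have
\[
	[\theta_1,\theta_2]=\frac{\partial B}{\partial u}\theta_2-\frac{\partial B}{\partial X_a}\theta_1.
\]
So exchanging two adjacent letters changes $\theta Q$ by a sum of terms $G'\cdot\theta' Q$, where $\theta'$ has length $j'<j$ and $\deg G'=O(w(j-j'))$.
These terms satisfy the bound \eqref{E:all words}, by induction and the choice of $C_2$.
We may therefore assume that $\theta=\theta_1\theta'$.
With $G=\theta'Q$, the chain rule gives
\[
	(\theta_1G)(\gamma_v) = B(\gamma_v)\,\frac{dG(\gamma_v)}{du} - \frac{dX_a(\gamma_v)}{du}\,(\theta_2G)(\gamma_v).
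\]
Here $\ord_t B(\gamma_v) \ge -w$, and $d/du$ raises $\ord_t$ by at least $1$.
The inductive hypothesis applies to both terms, and the claim follows.

Now let $G=\theta Q$ for any such word.
Then $G$ has size $O(w^2)$, and $\ord_t G(\gamma_v) \ge 1$.
For $v \in T$, the Schwarz lemma on $\DD_v$, applied to $t^{N\deg G}G(\gamma_v)$, gives
\[
	|G(P)|_v \le C_v^{w^2}\,\rho_v/|u_0|_v.
\]
For $v \notin T$, the coordinates of $P$ are bounded by an adelic constant because $x$ is preperiodic, so $|G(P)|_v \le C_v^{w^2}$.
If $G(P) \ne 0$, the product formula and \eqref{E:mass} yield $h(u_0)=O(w^2)$, contradicting \eqref{E:large} for large $S_0$.
Thus $(\theta Q)(P)=0$ for all words of length at most $2w$.
Since $\theta_1,\theta_2$ span the tangent space at the smooth point $P$, this proves the proposition.
\end{proof}

\subsection{A gap principle}

Let $A \subset V$ be an irreducible curve through $P$ on which $u$ is nonconstant.
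Let $D(A)$ be its degree over the $u$-line, and put
\[
	H(A) \colonequals D(A)\bigl(1+\hh(X_b|_A)\bigr).
\]
By \eqref{E:escape} and Lemma~\ref{L:heights}(a), a function $G$ of size $O(\lambda)$ satisfies
\begin{equation}\label{E:restriction}
	D(A)\,\hh(G|_A)=O(\lambda H(A)).
\end{equation}
Fix $Q$ as in Proposition~\ref{P:auxiliary}.

\begin{lemma}\label{L:divisor}
The function $u$ is nonconstant on each component $A$ of $\{Q=0\}$ through $P$, and $\sum_A \ord_A(Q)\,H(A)=O(wS)$.
\end{lemma}

\begin{proof}
Let $\Psi \in \Q[u,X_b]$ be the norm of $Q$.
It is nonzero because $V$ is integral.
Each value of $\Psi$ is a product of $\Delta$ values of $Q$.
So \eqref{E:escape} shows that both $\deg_{X_b}\Psi$ and $\mm(\Psi)$ are $O(w^2\Delta)=O(wS)$.
If $u$ were constant on $A$, then $u-u_0$ would divide $\Psi$.
This would give $h(u_0)=O(wS)$, contradicting \eqref{E:large}.
Hence each $A$ accounts for $\ord_A(Q)D(A)$ roots of $\Psi$ in $\kbar$, all of height $\hh(X_b|_A)$.
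Apply Lemma~\ref{L:heights}(b).
\end{proof}

\begin{lemma}\label{L:gap}
There is a constant $C_3$ with the following property.
Let $A$ be an irreducible curve through $P$ on which $u$ is nonconstant, and suppose that $H(A) \le \sqrt{w}\,S \mult_P(A)$.
Then $Q$ vanishes on $A$, and $H(A) \le C_3S$.
\end{lemma}

\begin{proof}
Let $j=\ord_A(Q) \ge 0$, and suppose that $j \le w$.
The vector field $\theta_2$ is generically transverse to $A$, since $u$ is nonconstant and $B$ is nonzero on $A$.
So $\varphi \colonequals (\theta_2^jQ)|_A$ is nonzero.
The function $\theta_2^jQ$ has multiplicity greater than $w$ at $P$.
Hence $\varphi$ has at least $w\mult_P(A)$ zeros on the branches of $A$ at $P$.
By Lemma~\ref{L:heights}(c) and \eqref{E:restriction},
\[
	w \mult_P(A)\,h(u_0) = O(w^2H(A)).
\]
Thus $h(u_0)=O(w^{3/2}S)$, contradicting \eqref{E:large} for large $S_0$.
Therefore $j>w$, and Lemma~\ref{L:divisor} gives $H(A)=O(S)$.
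\end{proof}

\subsection{Sliding the window}

\begin{proof}[Proof of Theorem~\ref{T:degree}]
Start with a window in which $a=0$.
Summing over the components of $\{Q=0\}$ through $P$, we have $\sum_A \ord_A(Q)\mult_P(A)>2w$.
By Lemma~\ref{L:divisor}, some component satisfies $H(A)=O(S\mult_P(A))$.
Then $H(A) \le C_3S$, by Lemma~\ref{L:gap}.

Choose a branch of $A$ at $P$.
Along it, $X_0$ is a Puiseux series $\xi$ in $u-u_0$, algebraic over $k$, with constant term $x$.
Put $\xi_i=F^i(\xi)$; this has constant term $x_i$.
For each pair $(i,j)$ occurring in a window, let $\eta_{ij}$ be the $\ell$th root of $p_{ij}(\xi)$ with constant term $y_{ij}$.
For \emph{every} window $(a,E)$, the series $\xi_a$ and $(\eta_{ij})_{(i,j) \in E}$ parametrize an irreducible curve $A_{a,E}$ through the point $P$ of the corresponding surface.

We claim that for every window, $H(A_{a,E}) \le C_3S$, and the auxiliary polynomial of the window vanishes on $A_{a,E}$.
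Every window is reached from the first one by moves of the following two kinds.
\begin{itemize}
\item Replace one element of $E$.
This multiplies $D$ by at most $\ell$ and does not change $\xi_b$.
\item Replace $a$ by $a+1$, when $E$ does not involve the index $a$.
This does not increase $D$, and $\hh(\xi_{b+1}) \le d\,\hh(\xi_b)+O(1)$.
\end{itemize}
Each move multiplies $H$ by $O(1)$.
So if $H \le C_3S$ before a move, then $H \le \sqrt{w}\,S$ after it, provided that $S_0$ is large.
Lemma~\ref{L:gap} restores the bound $C_3S$, and the claim follows by induction.

Next we show that $\xi$ is preperiodic.

\emph{Case I: $n \le w$.}
Take a window with $b=m+n-1$; then $a \le m \le b$.
The function $F(X_b)-X_m$ has size $O(1)$ and vanishes at $P$.
If it were nonzero on $A_{a,E}$, then Lemma~\ref{L:heights}(c) and \eqref{E:restriction} would give $h(u_0)=O(S)$, contradicting \eqref{E:large}.
Thus $\xi_{m+n}=\xi_m$.

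\emph{Case II: $n>w$.}
Take a window with $a=m$, and translate all its indices by $jn$ for $j \ge 0$.
The resulting windows have the same surface and the same point $P$, so we may use one auxiliary polynomial $Q$ for all of them.
By the claim, their curves are among the finitely many components of $\{Q=0\}$.
Thus $\xi_{m+jn}$ takes only finitely many values as $j$ varies.

Let $D=[k(\xi):k]$.
Then $(x,c)$ lies on the dynatomic curve with generic point $(\xi,-g_du^d)$, and this curve has degree at most $dD$.
It remains to show that $\log D=O(w)$.
If $\log D \ge C_0w$, then by Lemma~\ref{L:independence}(b), the $R$ elements $p_{ij}(\xi)$ of the first window are independent modulo $\ell$th powers in $k(\xi)$.
In that case
\[
	C_3S \ge D(A) = D\ell^R = D\Delta/d^w \ge DS/(wd^w),
\]
so $D \le C_3wd^w$.
In either case $\log D=O(w)$.
With $S_0$ now fixed, $w=O(\sqrt{\log(s(c)+2)})$.
\end{proof}

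\section{Counting preperiodic points}\label{S:counting}

To pass from Theorem~\ref{T:degree} to Theorem~\ref{T:count}, we must count the dynatomic curves of small degree without knowing what they are.
We show that they all satisfy one linear differential equation, and that this equation has few preperiodic solutions.

\begin{proposition}\label{P:low degree}
For $D \ge 1$, at most $(2D)^{O(1)}$ preperiodic points of $F$ in $\kbar$ have degree at most $D$ over $k$.
\end{proposition}

\begin{proof}
Let $\lambda=\lceil C_4\log 2D\rceil$, with $C_4$ a large constant.
A prime will denote $d/du$, and ``order'' will mean $\ord_t$.

\emph{Step 1: Interpolation.}
Let $\mathcal{B}$ be the set of the $d^\lambda$ sequences $\beta$ with $\beta^{(\lambda)}=(1,1,\ldots)$.
Let $I_1,I_2 \in \Qbar((t))[z]$ be the polynomials of degree less than $d^\lambda$ with $I_1(z_\beta)=z_\beta'$ and $I_2(z_\beta)=z_\beta''$ for $\beta \in \mathcal{B}$.
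The Lagrange basis polynomial for $\beta$ is
\[
	\frac{F^\lambda(z)-F^\lambda(z_\beta)}{(z-z_\beta)\,(\partial F^\lambda/\partial z)(z_\beta)}.
\]
By Lemma~\ref{L:coding}, its value at $z_\sigma$ has order at least $N\max(\lambda-L(\sigma,\beta),0)$.
The differences $z_\sigma'-z_\beta'$ and $z_\sigma''-z_\beta''$ have order at least $NL(\sigma,\beta)$.
The basis polynomials sum to $1$, so $z_\sigma'-I_1(z_\sigma)$ and $z_\sigma''-I_2(z_\sigma)$ have order at least $N\lambda$ for all $\sigma \in \Sigma$.

\emph{Step 2: A differential equation.}
For $j \ge 0$ with base $d$ digits $\alpha_i$, put $Z_j=\prod_i F^i(z)^{\alpha_i}$ and $|j|=\sum_i\alpha_i$.
The $Z_j$ form a basis of $\Qbar[u,z]$ over $\Qbar[u]$, with $\deg_z Z_j=j$.
The leading term of $Z_j(z_\sigma)$ is $t^{-|j|}\prod_i\sigma_i^{\alpha_i}$.
Distinct characters of $\Sigma$ are linearly independent, so for $c_j \in \Qbar((t))$,
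\begin{equation}\label{E:orthogonal}
	\min_\sigma \ord_t \sum_j c_jZ_j(z_\sigma) = \min_j\,(\ord_t c_j-|j|).
\end{equation}

Let $G_1$ and $G_2$ range over the $\Qbar$-span of the $u^iZ_j$ with $j<d^{\lambda+1}$ and $i+|j| \le 0.95N\lambda$.
The mean of $|j|$ is $N\lambda/2+O(1)$, so there are at least $d^{\lambda+1}(0.9N\lambda-O(1))$ parameters.
Write $G_1I_1+G_2I_2=\sum c_jZ_j$, where $j<d^{\lambda+1}+d^\lambda$.
Require the coefficient of $t^i$ in $c_j$ to vanish for $1 \le i \le |j|+0.05N\lambda$.
This imposes at most $\frac43 d^{\lambda+1}(0.55N\lambda+O(1))$ linear conditions.
So there is a solution $(G_1,G_2) \ne (0,0)$.

Let $G_0=-\sum [c_j]Z_j$, where $[c_j] \in \Qbar[u]$ is the polynomial part of $c_j$.
By \eqref{E:orthogonal} and Step~1, each of $G_0,G_1,G_2$ is a polynomial of degree $O(\lambda)$ in $u$ and the $F^i(z)$ with $i \le \lambda+1$, and
\[
	\ord_t\bigl(G_0(z_\sigma)+G_1(z_\sigma)z_\sigma'+G_2(z_\sigma)z_\sigma''\bigr) \ge 0.05N\lambda \qquad\text{for all $\sigma \in \Sigma$.}
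\]

Let $\xi$ be preperiodic of degree $D' \le D$, and put $\varphi=G_0(\xi)+G_1(\xi)\xi'+G_2(\xi)\xi''$.
Then $\varphi$ has at least $0.05N\lambda D'$ zeros above $u=\infty$.
Since $\xi$ is integral, $\varphi$ has a pole of order at most $3(e-1)$ at a finite place of ramification index $e$.
By Lemma~\ref{L:words}(a), it has $O(D'\log 2D')$ poles in all.
For large $C_4$, this forces $\varphi=0$.

\emph{Step 3: The equation has few solutions.}
Let $\calA$ be a finite union of sets $\calA(\xi)$, with each $\xi$ of degree at most $D$.
Let $l=C_5\lambda$, with $C_5$ a large integer.
Suppose that $\#\calA>3d^{l+2}$.

Choose a nonzero $G \in \{G_1,G_2\}$.
It vanishes at fewer than $d^{\lambda+1}$ of the $z_\sigma$ with $\sigma \in \calA$.
The product of its values at the others is a nonzero polynomial in $u$, and each value has order at least $-N\lambda$.
So at least half of these values have order at most $N\lambda$.

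An element $\sigma \in \calA$ is determined by its first $l$ symbols together with the list of its symbols at those indices $L(\sigma,\tau)$, for $\tau \in \calA-\{\sigma\}$, that are at least $l$.
So at most $d^{l+2}$ elements have fewer than three such indices.
Hence we can choose $\sigma \in \calA$ having three such indices, with $\ord_t G(z_\sigma) \le N\lambda$.

Let $\tau \in \calA$ have $L \colonequals L(\sigma,\tau) \ge l$, and put $\delta=z_\tau-z_\sigma$.
By the chain rule, the first and second divided differences of the $G_i$ at $z_\sigma$ and $z_\tau$ have poles of order $O(\lambda)$.
Subtract the equations of Step~2 for $z_\tau$ and $z_\sigma$, and divide by $\delta$.
This gives
\[
	\ord_t\Bigl(W+G_1(z_\sigma)\frac{\delta'}{\delta}+G_2(z_\sigma)\frac{\delta''}{\delta}\Bigr) \ge Nl-O(\lambda),
\]
where $W \in \Qbar((t))$ does not depend on $\tau$.
With $e=1-NL$, the leading terms of $\delta'/\delta$ and $\delta''/\delta$ are $et$ and $e(e-1)t^2$.
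Three different values of $L$ therefore give a linear system in $W$, $tG_1(z_\sigma)$, $t^2G_2(z_\sigma)$ whose matrix is invertible over $\Qbar[[t]]$.
Thus $\ord_t G(z_\sigma) \ge Nl-O(\lambda)$, a contradiction for large $C_5$.
We conclude that $\#\calA \le 3d^{l+2}=(2D)^{O(1)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:count}]
Let $D$ be the bound in Theorem~\ref{T:degree}.
The number of preperiodic points of $f_c$ in $K$ is at most the sum of the degrees of the dynatomic curves of degree at most $D$.
This sum counts the generic preperiodic points of degree at most $D$ over $\Qbar(c)$.
These have degree at most $D$ over $k$, so there are at most $(2D)^{O(1)}$ of them by Proposition~\ref{P:low degree}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:unicritical}]
We use the classification of the dynatomic curves of $z^d+c$, due to Bousch, Lau--Schleicher, Morton, and Gao, and collected in \cite[Theorem~2.1]{DP20}.
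If the generic point of such a curve enters an $n$-cycle after exactly $m$ steps, then its degree is
\[
	d^{\max(m-1,0)} \sum_{e \mid n} \mu(n/e)d^e \;\ge\; d^{m+n-1}/2.
\]
Every point of this curve has an orbit with at most $m+n$ elements.
For the curve given by Theorem~\ref{T:degree}, the displayed inequality yields $m+n=O(\sqrt{\log(s(c)+2)})$.
\end{proof}

\end{document}
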